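\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}

\title[Omitted values on nilpotent covers]{Omitted values on nilpotent covers of quasi-projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We use central deck transformations in place of derivatives to prove a Picard theorem for nilpotent covers of smooth complex quasi-projective varieties: a nonconstant meromorphic or algebroid function on such a cover omits at most countably many values. Over a hyperbolic curve, all but finitely many of these values are limits along cusps, and there can be infinitely many. As applications, we obtain a new case of Zilber's quasiminimality conjecture, which remains open in general, and we show that a nonconstant function built from iterated integrals by algebraic operations and composition with arbitrary meromorphic functions has cocountable range.
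\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

A \emph{nilpotent cover} of a complex manifold $M$ is a connected unramified Galois cover $X\to M$ whose deck group has a nilpotent subgroup of finite index. Infinite cyclic covers and the Riemann surfaces of the polylogarithms are examples. We ask how many values a function on $X$ can omit when $M$ is quasi-projective.

By theorems of Lyons--Sullivan \cite{LS} and Lin \cite{Lin}, every bounded holomorphic function on $X$ is constant. When $M$ is a curve, the same holds for bounded harmonic functions \cite{LS}, so the values omitted by a nonconstant meromorphic function form a set of capacity zero. The Liouville property alone gives nothing more, since the complement of a Cantor set of capacity zero also has it. On the other hand, no finite bound is possible. The curve
\begin{equation}\label{curve}
\{(z_1,z_2)\in\C^2 \mid e^{z_1}+e^{z_2}=1\}
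\end{equation}
is a $\Z^2$-cover of $\C\setminus\{0,1\}$, and on it the function $z_1$ omits all of $2\pi i\Z$.

We show that this example is the worst case (see Section \ref{derive}).

\begin{theorem}\label{main}
Let $X$ be a nilpotent cover of a smooth connected complex quasi-projective variety, and let $Z\subset X\times\PP^1$ be an irreducible closed analytic hypersurface. Then the image of $Z$ in $\PP^1$ is a single point or has countable complement. In particular, a nonconstant meromorphic function on $X$ omits at most countably many values.
\end{theorem}

No growth condition is imposed on $Z$. Over a curve, one can also say where the omitted values come from (see Definitions \ref{defalg} and \ref{defcusp} for the terminology).

\begin{theorem}\label{curves}
Let $X$ be a nilpotent cover of a smooth hyperbolic algebraic curve, and let $Z$ be a nonconstant algebroid function of degree $n$ on $X$. Then all but finitely many of the values omitted by $Z$ are cuspidal, that is, they are limits of $Z$ along a cusp. Each of the countably many cusps contributes at most $n$ values.
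\end{theorem}

The gap between ``capacity zero'' and ``countable'' matters for Zilber's quasiminimality conjecture \cite{Zi}, which predicts that every subset of $\C$ definable in $(\C,+,\cdot,\exp)$ is countable or cocountable. Bays and Kirby \cite{BK} derived the conjecture from exponential-algebraic closedness, and Gallinaro and Kirby \cite{GK} proved its analogue for complex powers. Building on Henson--Rubel \cite{HR}, Boxall \cite{Bo} proved it for the sets $\{x\mid \exists y\ t(x,y)=0\}$ given by a single exponential term $t$. Images of curves cut out by terms are singled out as an open case by Frank \cite{Fr}. Dembner \cite{De} showed that two equations in two unknowns already give a counterexample if $\exp$ is replaced by suitable entire functions.

Theorem \ref{main} allows any number of equations of logarithmic type, together with one further equation whose coefficients are arbitrary entire functions.

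\begin{corollary}[a case of Zilber's conjecture]\label{zilber}
Let $V\subset\C^N$ be an algebraic set, let $u_1,\dots,u_r$ be polynomials on $\C^N$, and put
$$\mathcal E=\{(y,z)\in V\times\C^r \mid e^{z_i}=u_i(y)\text{ for } i=1,\dots,r\}.$$
For any entire functions $a_0,\dots,a_d$ on $\C^{N+r}$, for instance exponential terms of any depth, the set
$$\{x\in\C \mid a_0(y,z)+a_1(y,z)x+\dots+a_d(y,z)x^d=0\text{ for some }(y,z)\in\mathcal E\}$$
is countable or cocountable.
\end{corollary}

Thus an entire function of two variables is either constant on the curve \eqref{curve}, or takes on it every value outside a countable set. Theorem \ref{main} also applies to multivalued functions of one variable.

\begin{corollary}[Picard theorem for iterated integrals]\label{iterated}
Let $M$ be a smooth connected algebraic curve. Let $K_0\subset K_1\subset\dots\subset K_m$ be fields of meromorphic germs at a point of $M$ such that:
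\begin{enumerate}
\item $K_0$ is generated over $\C(M)$ by finitely many iterated integrals of regular algebraic $1$-forms on $M$;
\item $K_{j+1}=K_j(t)$, where either $t$ is algebraic over $K_j$, or $t=g(u)$ for a holomorphic germ $u\in K_j$ and a meromorphic function $g$ on $\C$.
\end{enumerate}
Then the analytic continuations of any nonconstant $f\in K_m$ take all complex values, with at most countably many exceptions.
\end{corollary}

This covers every elementary function in which logarithms are applied only to algebraic functions. It also covers functions such as $e^{\sqrt{\log y}}+\operatorname{Li}_2(y)\,\Gamma(\log(1-y))$.

We do not prove Zilber's conjecture. In Corollary \ref{zilber} the variable $x$ must enter polynomially, and in Corollary \ref{iterated} logarithms of transcendental functions are not allowed. The statement for all elementary functions, which the conjecture predicts, is left open.

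\medskip

The classical second main theorem does not suffice here, because its ramification term can be much larger than the characteristic of the function. We therefore compare a function with its translate under a central deck transformation. Replacing the derivative by a shift is the idea of the difference Nevanlinna theory of Halburd and Korhonen \cite{HK}. Applying Harnack's inequality along central elements goes back to Margulis \cite{Ma}, and was used for covers in \cite{LS,Lin}. The Brownian form of the first main theorem is due to Davis \cite{Da} and Carne \cite{Ca}. The new difficulty is that a deck transformation may move points deep in a cusp arbitrarily far. We measure proximity only at returns to the complement of the cusps, and show that the first main theorem remains an equality there for every omitted value which is not cuspidal.

The paper is arranged as follows. Sections \ref{pre} and \ref{bm} gather the facts we need about algebroid functions and Brownian motion. In Section \ref{mr} we state three estimates and deduce from them all of the results above. The estimates are proved in Sections \ref{compare} and \ref{char}.

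\section{Analytic preliminaries}\label{pre}

\subsection{Algebroid functions}

We identify the space of effective divisors of degree $n$ on $\PP^1$ with the projective space $\PP^n$ of binary forms of degree $n$.

\begin{definition}\label{defalg}
An \emph{algebroid function} of degree $n$ on a connected Riemann surface $X$ is an irreducible closed analytic curve $Z\subset X\times\PP^1$ whose projection to $X$ is finite of degree $n$. It is \emph{constant} if $Z=X\times\{b\}$ for some $b$. It \emph{omits} $b\in\PP^1$ if $Z$ is disjoint from $X\times\{b\}$.
\end{definition}

The fibres $Z_x\subset\PP^1$ define a holomorphic map $\Phi\colon X\to\PP^n$, which is constant only if $Z$ is. The value $b$ is omitted exactly when $\Phi$ avoids the hyperplane $H_b$ of forms vanishing at $b$. By the Vandermonde determinant, the hyperplanes $H_b$ are in general position.

\subsection{Proximity functions}

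For $b\in\PP^1$, let $\hat b\in\C^2$ be a unit vector representing $b$. Then $\chi(a,b)=|\det(\hat a,\hat b)|\le 1$ is the chordal metric. Fix a Hermitian norm on binary forms of degree $n$, scaled so that the functions
$$\psi_b(P)=\log\frac{\|P\|}{|P(\hat b)|},\qquad 
s(P,Q)=\log\frac{\|P\|^n\|Q\|^n}{|\Res(P,Q)|}$$
are nonnegative. They are continuous functions on $\PP^n$ and $\PP^n\times\PP^n$, with values in $[0,\infty]$.

Let $\alpha_1,\dots,\alpha_n$ and $\beta_1,\dots,\beta_n$ be the roots of $P$ and $Q$. By compactness, the norm of $\prod_i\det(\,\cdot\,,\hat\alpha_i)$ is bounded above and below by positive constants. Hence
\begin{equation}\label{roots}
\psi_b(P)=\sum_i\log\frac1{\chi(b,\alpha_i)}+O(1),\qquad
s(P,Q)=\sum_{i,j}\log\frac1{\chi(\alpha_i,\beta_j)}+O(1),
\end{equation}
with errors depending only on $n$.

\begin{lemma}\label{elem}
Let $b_1,\dots,b_q\in\PP^1$ be distinct. There is a constant $C$ such that, for all $P,Q$ and all $b\in\PP^1$:
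\begin{enumerate}
\item[(a)] $\sum_k\psi_{b_k}(P)\le n\max_k\psi_{b_k}(P)+C$;
\item[(b)] $\min\{\psi_b(P),\psi_b(Q)\}\le n\,s(P,Q)+C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\varepsilon>0$ be less than half the distance between any two of the $b_k$. At most $n$ of the $b_k$ lie within $\varepsilon$ of a root of $P$. For the others, $\psi_{b_k}(P)$ is bounded by \eqref{roots}.

(b) Let $\mu$ be the minimum on the left. By \eqref{roots}, each of $P$ and $Q$ has a root at distance $O(e^{-\mu/n})$ from $b$. These two roots are at distance $O(e^{-\mu/n})$ from each other. All terms of the second sum in \eqref{roots} are nonnegative, so $s(P,Q)\ge\mu/n-O(1)$.
\end{proof}

\subsection{Maps omitting many hyperplanes}

Let $\HH$ be the hyperbolic plane, with distance $d$ and Laplacian $\Delta$. The complement of $2n+1$ hyperplanes in general position is hyperbolically embedded in $\PP^n$. We use two classical consequences of this fact.

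\begin{theorem}[{see \cite[Sections 3.10 and 6.3]{Ko}}]\label{embed}
Let $U\subset\PP^n$ be the complement of $2n+1$ hyperplanes in general position.
\begin{enumerate}
\item[(a)] Every holomorphic map $\HH\to U$ is Lipschitz for the Fubini--Study metric.
\item[(b)] Every holomorphic map from a punctured disc to $U$ extends to a holomorphic map from the disc to $\PP^n$.
\end{enumerate}
\end{theorem}

\section{Brownian motion on hyperbolic curves}\label{bm}

Let $M=\Lambda\backslash\HH$ be a smooth hyperbolic algebraic curve, so that $\Lambda$ is a torsion-free lattice in $\mathrm{PSL}_2(\R)$. A Galois cover of $M$ has the form $X=N\backslash\HH$, with $N$ normal in $\Lambda$ and deck group $G=\Lambda/N$. We regard functions on $X$ as $N$-invariant functions on $\HH$. The stochastic calculus that we use can be found in \cite{RY}.

\subsection{Cusps and return times}

Choose disjoint horocyclic neighbourhoods of the punctures of $M$. Their preimage in $\HH$ is a countable union of disjoint open horoballs, which we call the \emph{cusps}. Its complement $\HH_0$ is closed and $\Lambda$-invariant, and $\Lambda\backslash\HH_0$ is compact. Each cusp is isometric to the region $\{y>1\}$ of the upper half-plane. We call $y$ its \emph{height}.

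\begin{definition}\label{defcusp}
Let $Z$ be an algebroid function on $X$. A point $b\in\PP^1$ is a \emph{cuspidal value} of $Z$ if, in some cusp, the distance from $b$ to $Z_\tau$ tends to $0$ as $y(\tau)\to\infty$.
\end{definition}

Since $Z_\tau$ has at most $n$ points, each cusp gives at most $n$ cuspidal values.

Let $(B_t)$ be Brownian motion on $\HH$ with generator $\Delta$. We write $\Prob_\tau$ and $\E_\tau$ for its law and expectation when $B_0=\tau$. In a cusp we have $\log y\ge0$ and $\Delta\log y=-1$. Therefore the exit time $R$ from the cusp satisfies
\begin{equation}\label{exit}
\E_\tau R\le\log y(\tau).
\end{equation}

For a starting point in $\HH_0$, define the \emph{return times} $0=S_0<S_1<\cdots$ as follows. Let $S_j'$ be the first time after $S_j$ at which $B$ is at distance $1$ from $B_{S_j}$. Let $S_{j+1}$ be the first time $t\ge S_j'$ at which $B_t\in\HH_0$.

A point of a cusp within distance $1$ of $\HH_0$ has $\log y\le1$, so \eqref{exit} gives $\E_\tau S_j<\infty$. The increments $S_j'-S_j$ are positive, independent and identically distributed, so $S_j\to\infty$ almost surely. For $\sigma\in\Lambda$, the paths $B$ and $\sigma B$ have the same return times.

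\subsection{Dynkin's inequality and the Liouville property}

\begin{lemma}\label{dynkin}
Let $w\colon\HH\to[0,\infty]$ be continuous, with $w(\tau)<\infty$. Suppose that $w-\varphi$ is superharmonic, where $\varphi$ is smooth and $\Delta\varphi\ge0$. Then every almost surely finite stopping time $S$ satisfies
$$\E_\tau\, w(B_S)\le w(\tau)+\E_\tau\int_0^S\Delta\varphi(B_t)\,dt.$$
\end{lemma}

\begin{proof}
Replace $S$ by its minimum with the exit time from a ball about $\tau$. The inequality then follows from Dynkin's formula for $\varphi$ and the supermartingale property of $(w-\varphi)(B_t)$. Now let the radius tend to infinity and apply Fatou's lemma.
\end{proof}

Brownian motion on $M$ is recurrent. Hence the following theorem applies to the covers that we consider.

\begin{theorem}[Lyons--Sullivan \cite{LS}]\label{liouville}
On a connected Galois cover of a recurrent Riemannian manifold with nilpotent deck group, every bounded harmonic function is constant.
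\end{theorem}

\section{Omitted values. Statements of results}\label{mr}

Here we state the three estimates on which the paper rests, and derive the theorems and corollaries of the Introduction from them.

\subsection{The three estimates}\label{setting}

We keep the notation of Section \ref{bm}, and assume that $G$ is nilpotent. Let $Z$ be a nonconstant algebroid function of degree $n$ on $X$ which omits at least $2n+1$ values. Lift the associated map $\Phi\colon\HH\to\PP^n$ to a holomorphic family $P_\tau$ of nonzero binary forms, and put
$$\psi_b(\tau)=\psi_b(P_\tau),\qquad \kappa(\tau)=\Delta\log\|P_\tau\|.$$
Both functions are $N$-invariant. The function $\kappa$ is a constant multiple of $|d\Phi|^2$. So it is smooth and nonnegative, and it is bounded by Theorem \ref{embed}(a). If $b$ is omitted, then $\psi_b$ is smooth and $\Delta\psi_b=\kappa$.

For $\tau\in\HH_0$, define the \emph{characteristic function}
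$$T_j(\tau)=\E_\tau\int_0^{S_j}\kappa(B_t)\,dt<\infty .$$
The first estimate is proved in Section \ref{compare}.

\begin{proposition}\label{central}
Suppose that the image of $\sigma\in\Lambda$ in $G$ is central. Then there is a constant $K\ge1$ such that, for every omitted value $b$ and every $\tau\in\HH_0$,
$$K^{-1}\bigl(1+\psi_b(\tau)\bigr)\le 1+\psi_b(\sigma\tau)\le K\bigl(1+\psi_b(\tau)\bigr).$$
\end{proposition}

It is essential that $K$ does not depend on $b$. The other two estimates are proved in Section \ref{char}.

\begin{proposition}\label{fmt}
If $b$ is omitted and is not cuspidal, then for all $\tau\in\HH_0$ and $j\ge0$,
$$\E_\tau\,\psi_b(B_{S_j})=\psi_b(\tau)+T_j(\tau).$$
\end{proposition}

\begin{proposition}\label{unbounded}
For every $\tau\in\HH_0$, we have $T_j(\tau)\to\infty$ as $j\to\infty$.
\end{proposition}

Together they give the following substitute for the second main theorem.

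\begin{theorem}\label{smt}
Let $\sigma$ and $K$ be as in Proposition \ref{central}, and suppose that $\sigma Z\ne Z$ in $X\times\PP^1$. Then $Z$ omits at most $n^3K(K+1)$ values which are not cuspidal.
\end{theorem}

\begin{proof}
The irreducible curves $Z$ and $\sigma^{-1}Z$ are distinct, so they meet in a discrete set. Hence the holomorphic function $\Res(P_\tau,P_{\sigma\tau})$ is not identically zero. Put
$$s(\tau)=s(P_\tau,P_{\sigma\tau})=n\log\|P_\tau\|+n\log\|P_{\sigma\tau}\|-\log|\Res(P_\tau,P_{\sigma\tau})|.$$
Fix $\tau_0\in\HH_0$ with $s(\tau_0)<\infty$, and write $T_j=T_j(\tau_0)$.

Let $b_1,\dots,b_q$, with $q\ge1$, be distinct omitted values which are not cuspidal. Below, $O(1)$ denotes a quantity bounded independently of $j$ and $\tau$. On $\HH_0$, Proposition \ref{central} and Lemma \ref{elem}(b) give
$$\psi_{b_k}\le K\min\{\psi_{b_k},\psi_{b_k}\circ\sigma\}+K\le nKs+O(1).$$
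By Lemma \ref{elem}(a), it follows that $\sum_k\psi_{b_k}\le n^2Ks+O(1)$ on $\HH_0$. Evaluate this at $B_{S_j}\in\HH_0$ and take expectations. By Proposition \ref{fmt},
\begin{equation}\label{one}
q\,T_j\le n^2K\,\E_{\tau_0}s(B_{S_j})+O(1).
\end{equation}

Next, apply Lemma \ref{dynkin} to $w=s$ and $\varphi(\tau)=n\log\|P_\tau\|+n\log\|P_{\sigma\tau}\|$. The process $\sigma B$ is a Brownian motion starting at $\sigma\tau_0$, with the same return times as $B$. Therefore
\begin{equation}\label{two}
\E_{\tau_0}s(B_{S_j})\le s(\tau_0)+nT_j+nT_j(\sigma\tau_0).
\end{equation}

To bound the last term, use Proposition \ref{fmt} at $\sigma\tau_0$, then Proposition \ref{central}, and then Proposition \ref{fmt} at $\tau_0$:
\begin{equation}\label{three}
T_j(\sigma\tau_0)\le\E_{\tau_0}\psi_{b_1}(\sigma B_{S_j})\le K\bigl(1+\E_{\tau_0}\psi_{b_1}(B_{S_j})\bigr)=KT_j+O(1).
\end{equation}
Combining \eqref{one}--\eqref{three} yields $q\,T_j\le n^3K(K+1)\,T_j+O(1)$. Since $T_j\to\infty$ by Proposition \ref{unbounded}, we get $q\le n^3K(K+1)$.
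\end{proof}

\subsection{Proofs of Theorems \ref{curves} and \ref{main}}\label{derive}

\begin{proof}[Proof of Theorem \ref{curves}]
We may assume that $Z$ omits at least $2n+1$ values. Replacing $M$ by a finite cover, we may also assume that $G$ is nilpotent. This does not change the cuspidal values. We argue by induction on the nilpotency class of $G$.

Suppose that $G$ is trivial. By Theorem \ref{embed}(b), the map $\Phi$ extends to the smooth compactification $\overline M$ of $M$. Thus $Z$ extends to a compact irreducible curve in $\overline M\times\PP^1$, which maps onto $\PP^1$ because $Z$ is nonconstant. Only the finitely many values lying over the punctures can be omitted.

Suppose that $G$ is nontrivial. If some central element of $G$ does not preserve $Z$, then Theorem \ref{smt} applies. Otherwise $Z$ descends to a nonconstant algebroid function on the quotient of $X$ by the centre of $G$. It has the same degree, the same omitted values and the same cuspidal values. The deck group now has smaller class, so the induction hypothesis applies.
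\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\pi\colon X\to M$ be the cover. We may assume that some point of $\PP^1$, say $\infty$, is not in the image of $Z$. Then $Z\to X$ is proper with finite fibres, so $Z$ is the zero set of a polynomial
$$t^n+c_1t^{n-1}+\dots+c_n$$
whose coefficients are holomorphic on $X$. If all the $c_k$ are constant, then $Z=X\times\{b\}$ by irreducibility.

Otherwise, choose $x\in X$ and a tangent vector $v$ at $x$ with $dc_k(v)\ne0$ for some $k$. Choose a smooth connected locally closed algebraic curve $C\subset M$ which passes through $\pi(x)$ and is tangent to $d\pi(v)$. After removing finitely many other points, $C$ is hyperbolic. Let $X_C$ be the component of $\pi^{-1}(C)$ containing $x$. It is a nilpotent cover of $C$, since its deck group is a subgroup of that of $\pi$.

The function $c_k$ is nonconstant on $X_C$. Hence some irreducible component of $Z\cap(X_C\times\PP^1)$ is a nonconstant algebroid function on $X_C$. By Theorem \ref{curves}, it omits only countably many values, and so does $Z$.
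\end{proof}

\begin{example}
On the curve \eqref{curve}, the function $z_1$ tends to $2\pi ik$, with $k\in\Z$, along the cusps over $e^{z_1}=1$. It tends to $\infty$ along the other cusps. So all of its omitted values are cuspidal. Here one also sees why Proposition \ref{central} is restricted to $\HH_0$: in a cusp where $z_1\to0$, the translate $z_1+2\pi i$ stays away from $0$.

Omitted values need not be cuspidal. If $\omega\neq0$ is a holomorphic $1$-form on a compact hyperbolic curve, then $\exp\int\omega$ omits $0$ and $\infty$ on the maximal abelian cover, which has no cusps.
\end{example}

\begin{remark}
Theorem \ref{main} fails for solvable covers, since these can carry nonconstant bounded holomorphic functions \cite{LZ}. It also fails if $Z$ is allowed to have codimension two, already for $X=\C^2$, by the construction in \cite{De}.
\end{remark}

\subsection{Proofs of the corollaries}

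\begin{proof}[Proof of Corollary \ref{zilber}]
Partition $V\setminus\{u_1\cdots u_r=0\}$ into finitely many smooth connected locally closed subvarieties $M$. The part of $\mathcal E$ over $M$ is a principal $\Z^r$-bundle. It has countably many components $X$, each an abelian cover of $M$. It suffices to treat one such $X$.

If all the $a_k$ vanish identically on $X$, we obtain every $x\in\C$. Otherwise the homogenized equation defines a countable union of irreducible hypersurfaces in $X\times\PP^1$. By Theorem \ref{main}, the image of each of them in $\PP^1$ is a point or is cocountable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{iterated}]
The iterated integrals are entries of flat sections of a connection on $M$ with unipotent monodromy. So they are single-valued on some nilpotent cover $X$ of $M$. We are free to move the base point slightly at any stage.

We claim that for each $j$ there are a closed countable set $A\subset X$ and a finite connected unramified cover $Y\to X\setminus A$, such that all elements of $K_j$ continue to meromorphic functions on $Y$. This is clear for $j=0$.

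If $t$ is algebraic over $K_j$, pass to its Riemann surface, which is a finite branched cover of $Y$, and let $D\subset Y$ be the branch locus. If $t=g(u)$, let $D\subset Y$ be the set of poles of $u$. In both cases $D$ is closed and discrete in $Y$, so its image is closed and discrete in $X\setminus A$. Add this image to $A$, and remove its preimage from the cover. The enlarged set $A$ is still closed and countable, and removing a discrete set preserves connectedness. This proves the claim.

Now take $j=m$, and let $n$ be the degree of $Y\to X\setminus A$. The values of $f$ on the fibres define a nonconstant holomorphic map $\Phi\colon X\setminus A\to\PP^n$. Suppose that $f$ omits uncountably many values on $Y$.

Let $A'\subset A$ be the closed set of points near which $\Phi$ does not extend holomorphically. The extension of $\Phi$ to $X\setminus A'$ acquires at most $n$ new values at each point of $A$. So it still avoids uncountably many of the hyperplanes $H_b$. By Theorem \ref{embed}(b), the set $A'$ has no isolated point. Since it is closed and countable, it is empty.

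Thus $\Phi$ extends to $X$, and defines a curve in $X\times\PP^1$ which omits uncountably many values. Since $\Phi$ is nonconstant, some irreducible component of this curve is nonconstant. This contradicts Theorem \ref{main}.
\end{proof}

\section{Central deck transformations. Proof of the comparison}\label{compare}

We work in the setting of Section \ref{setting}. The first step is a Harnack inequality which is uniform in the omitted value.

\begin{lemma}\label{harnack}
For every $\rho>0$ there is a constant $K(\rho)$ such that
$$1+\psi_b(\tau')\le K(\rho)\bigl(1+\psi_b(\tau)\bigr)$$
whenever $b$ is omitted and $d(\tau,\tau')\le\rho$.
\end{lemma}

\begin{proof}
By Theorem \ref{embed}(a), there is $r_0>0$ such that the lines $\Phi(\tau)$ and $\Phi(\tau')$ make an angle of at most $\pi/3$ whenever $d(\tau,\tau')\le r_0$.

Fix $\tau$, and let $Q$ be a unit vector on the line $\Phi(\tau)$. On the ball of radius $r_0$ about $\tau$, the holomorphic lift $\widetilde P_{\tau'}=P_{\tau'}/\langle P_{\tau'},Q\rangle$ satisfies $1\le\|\widetilde P_{\tau'}\|\le2$. Since $b$ is omitted, the function
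$$h(\tau')=\log 2-\log|\widetilde P_{\tau'}(\hat b)|$$
is harmonic on this ball, and
$$0\le\psi_b\le h\le\psi_b+\log2 .$$
Harnack's inequality for $h$ proves the lemma for $\rho=r_0/2$, with a constant independent of $\tau$ and $b$. The general case follows by subdividing the geodesic from $\tau$ to $\tau'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{central}]
Consider the continuous function $\delta(\tau)=d(\tau,N\sigma\tau)$. For $\lambda\in\Lambda$ we have $\lambda^{-1}N\sigma\lambda=N\sigma$, because $\sigma$ is central modulo $N$. Hence $\delta$ is $\Lambda$-invariant. As $\Lambda\backslash\HH_0$ is compact, $\delta$ is bounded on $\HH_0$, say strictly less than $\rho$.

So for each $\tau\in\HH_0$ there is $\nu\in N$ with $d(\tau,\nu\sigma\tau)<\rho$. Since $\psi_b(\nu\sigma\tau)=\psi_b(\sigma\tau)$, Lemma \ref{harnack} gives both inequalities with $K=K(\rho)$.
\end{proof}

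\section{The characteristic function}\label{char}

We remain in the setting of Section \ref{setting}, and let $\kappa_0$ be an upper bound for $\kappa$.

\subsection{Proof of Proposition \ref{fmt}}

Everything depends on what happens during one visit to a cusp.

\begin{lemma}\label{cusp}
Let $b$ be an omitted value which is not cuspidal. Let $\tau$ lie in a cusp, and let $R$ be the exit time from that cusp. Then
$$\E_\tau\,\psi_b(B_R)=\psi_b(\tau)+\E_\tau\int_0^R\kappa(B_t)\,dt .$$
\end{lemma}

\begin{proof}
Identify the cusp with $\{y>1\}$, and let $F(\tau)=\E_\tau\int_0^R\kappa(B_t)\,dt$ be the Green potential of $\kappa$ there. By \eqref{exit},
$$0\le F\le\kappa_0\log y .$$
Thus $F$ is finite, satisfies $\Delta F=-\kappa$, and extends continuously by $0$ to the line $\{y=1\}$.

It follows that $\psi_b+F$ is a nonnegative harmonic function on a half-plane. It is continuous up to the boundary line, where it equals $\psi_b$. By the Herglotz representation, it is the Poisson integral of these boundary values plus a nonnegative multiple of $y-1$. By conformal invariance of Brownian motion, this means that
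$$\psi_b(\tau)+F(\tau)=\E_\tau\,\psi_b(B_R)+c\,\bigl(y(\tau)-1\bigr)$$
for a constant $c\ge0$.

If $c>0$, then $\psi_b\ge c(y-1)-\kappa_0\log y$, which tends to infinity with $y$. By \eqref{roots}, the distance from $b$ to $Z_\tau$ then tends to $0$, so $b$ is cuspidal. Hence $c=0$.
\end{proof}

Now let $\tau\in\HH_0$. Dynkin's formula on the closed unit ball about $\tau$ gives
$$\E_\tau\,\psi_b(B_{S_0'})=\psi_b(\tau)+\E_\tau\int_0^{S_0'}\kappa(B_t)\,dt .$$
If $B_{S_0'}\in\HH_0$, then $S_1=S_0'$. Otherwise $B_{S_0'}$ lies in a cusp, and $S_1$ is the time of exit from that cusp. The strong Markov property and Lemma \ref{cusp} therefore prove the proposition for $j=1$. Applying the strong Markov property at $S_j$, we get
$$\E_\tau\,\psi_b(B_{S_{j+1}})=\E_\tau\,\psi_b(B_{S_j})+\E_\tau\,T_1(B_{S_j}).$$
The last term equals $T_{j+1}(\tau)-T_j(\tau)$, and the proposition follows by induction. \qed

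\subsection{Proof of Proposition \ref{unbounded}}

Suppose that the increasing sequence $T_j(\tau_0)$ is bounded for some $\tau_0\in\HH_0$. Since $S_j\to\infty$, we have
$$\int_0^\infty\kappa(B_t)\,dt<\infty\qquad\Prob_{\tau_0}\text{-almost surely.}$$
Fix an omitted value $b$. The process $\psi_b(B_t)-\int_0^t\kappa(B_u)\,du$ is a continuous local martingale, and almost every path of it is bounded below. Hence it converges almost surely, and $\psi_b(B_t)$ stays bounded.

As $\Phi$ is nonconstant, there is a linear form $\ell$ for which
$$g(\tau)=\ell(P_\tau)/P_\tau(\hat b)$$
is nonconstant. This function is holomorphic and $N$-invariant, and $|g|\le\|\ell\|e^{\psi_b}$. So $g(B_t)$ is a time-changed planar Brownian motion with almost surely bounded paths. Its total time is therefore finite, and $g(B_t)$ converges $\Prob_{\tau_0}$-almost surely to a limit $g_\infty\in\C$.

The probability of convergence is a harmonic function of the starting point, and it attains the value $1$ at $\tau_0$. By the maximum principle, it is identically $1$. For a Borel set $U\subset\C$, the function $\tau\mapsto\Prob_\tau(g_\infty\in U)$ is then a bounded harmonic function on $X$. By Theorem \ref{liouville} it is constant, and by L\'evy's zero-one law the constant is $0$ or $1$. Hence there is $c\in\C$ such that $g_\infty=c$ almost surely, for every starting point.

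Start at a point $\tau$ with $g(\tau)\ne c$. Then a planar Brownian motion issued from $g(\tau)$ reaches $c$ in finite time with probability one. This is impossible, because points of the plane are polar. \qed

\end{document}
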